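\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BD}{\mathbb D}\nc{\BG}{\mathbb G}
\nc{\BL}{\mathbb L}\nc{\BP}{\mathbb P}\nc{\BT}{\mathbb T}\nc{\BZ}{\mathbb Z}
\nc{\CC}{\mathcal C}\nc{\DD}{\mathcal D}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}
\nc{\CI}{\mathcal I}\nc{\CL}{\mathcal L}\nc{\CM}{\mathcal M}\nc{\CN}{\mathcal N}
\nc{\CO}{\mathcal O}\nc{\CY}{\mathcal Y}
\nc{\fB}{\mathfrak B}\nc{\fC}{\mathfrak C}\nc{\fF}{\mathfrak F}\nc{\fH}{\mathfrak H}
\nc{\fS}{\mathfrak S}\nc{\fX}{\mathfrak X}\nc{\fZ}{\mathfrak Z}
\nc{\fb}{\mathfrak b}\nc{\fc}{\mathfrak c}\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}
\nc{\fl}{\mathfrak l}\nc{\fm}{\mathfrak m}\nc{\fn}{\mathfrak n}\nc{\fp}{\mathfrak p}
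\nc{\fs}{\mathfrak s}\nc{\fu}{\mathfrak u}
\nc{\sE}{\mathsf E}\nc{\sF}{\mathsf F}\nc{\sG}{\mathsf G}\nc{\sK}{\mathsf K}\nc{\sP}{\mathsf P}
\nc{\Hom}{\mathrm{Hom}}\nc{\RHom}{\mathrm{RHom}}\nc{\cHom}{\mathcal Hom}
\nc{\Ext}{\mathrm{Ext}}\nc{\Res}{\mathrm{Res}}\nc{\Sym}{\mathrm{Sym}}
\nc{\tr}{\mathrm{tr}\,}\nc{\ad}{\mathrm{ad}}\nc{\Id}{\mathrm{Id}}

\begin{document}

\title[Flags of sheaves and the elliptic Hall relations]{Flags of sheaves and the elliptic Hall relations in derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Negu\c t used flags of sheaves to define functors between derived categories of moduli spaces of sheaves, and showed that they induce the generators of the elliptic Hall algebra on $K$-theory. We prove that the functors attached to primitive lattice vectors already satisfy elliptic Hall relations: there is a Heisenberg decomposition for every slope, and an exact triangle for every basis of the lattice. This includes a conjecture of Negu\c t. Along the way we lift the Drinfeld double relation to derived categories.
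\end{abstract}

\maketitle

\section{Introduction}

Let $\CM$ be a moduli space of rank $r$ sheaves on a surface $S$. Its cohomology is a module over a Heisenberg algebra, as shown by Grojnowski \cite{Gr} and Nakajima \cite{Na} in rank one and by Baranovsky \cite{Ba} in any rank. In $K$-theory, Feigin--Tsymbaliuk \cite{FT} and Schiffmann--Vasserot \cite{SV} enlarged this to an action of the elliptic Hall algebra of \cite{BS}, which has a generator $P_u$ for each nonzero $u\in\BZ^2$. The geometry behind these generators was found by Negu\c t \cite{N1}. For framed sheaves on $\BP^2$, his main theorem computes the operators on $K$-theory which come from tautological line bundles on the spaces of flags:
$$
\fZ_k=\{\CF_0\supset\dots\supset\CF_k\ :\ \CF_{i-1}/\CF_i\cong\BC_s\text{ for one point }s\in S\}
$$
When $u=(\pm k,d)$ is primitive, it shows that $P_u$ is given by a single line bundle. This line bundle defines a functor $\sP_u$, and \cite{N1} asks for a description of such functors before one passes to $K$-theory. The following is known:

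\begin{itemize}
\item Negu\c t \cite{N2} extended the action to a class of projective surfaces. He compared $\sP_u\sP_v$ with $\sP_v\sP_u$ when $u,v$ lie in the same half plane and one of the two flags has length $1$, and he conjectured an exact triangle for arbitrary lengths.

\item Zhao \cite{Z1,Z2} compared the two compositions when $u,v$ lie in opposite half planes and both flags have length $1$. He leaves the other relations open.

\item Each half of the algebra is categorified by the Hall category of Porta--Sala \cite{PS}, whose actions are studied in \cite{DPS}. The objects underlying $\sP_u$ appear in \cite{GN,PT1,PT2}. They were related to Hodge modules by Ma \cite{Ma} and by Bezrukavnikov--Losev--Ma \cite{BLM}. The latter paper also constructs symmetric group actions on their powers, for a multiplicative commuting stack.
\end{itemize}

In this paper we remove the restrictions on the lengths. Theorem \ref{thm:main} gives, for every primitive $u=(k,d)$ with $k>0$, a decomposition:
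$$
\sP_{-u}\sP_u\ \cong\ \sP_u\sP_{-u}\ \oplus\ (rk\text{ twisted and shifted copies of the identity})
$$
For every positive basis $u,v$ of $\BZ^2$ it gives, up to an explicit twist, an exact triangle:
$$
\sP_v\sP_u\longrightarrow\sP_u\sP_v\longrightarrow\sP_{u+v}
$$
(the cases involving a vertical vector only concern flags of length $1$, and were known). These results hold in the settings of both \cite{N1} and \cite{N2}. When $u$ and $v$ lie in the same half plane, the triangle is the one conjectured in the introduction of \cite{N2}.

The relations between the two halves come from Theorem \ref{thm:double}, which compares the two compositions of \emph{any} raising and lowering functors. In particular, it applies to all the functors of \cite{N1}. Its proof stratifies one stack in two ways, in the spirit of the non-abelian localization theorem of \cite{HL}. We do not prove relations inside one half for imprimitive vectors, such as the commutativity conjecture of \cite{N2}. Nor do we study relations among our natural transformations. The paper is organized as follows:

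\begin{itemize}
\item In Section \ref{sec:flags} we define the functors and state the main theorem
\item In Section \ref{sec:double} we prove the categorical Drinfeld double relation
\item In Section \ref{sec:fixed} we compute coproducts of the flag objects by means of fixed loci
\item In Section \ref{sec:plane} we compute their endomorphisms, on the commuting stack
\item In Section \ref{sec:proof} we deduce the main theorem
\end{itemize}

\section{The Moduli Space of Flags of Sheaves}
\label{sec:flags}

\subsection{}
\label{sub:setting}
We work over $\BC$. Stacks, fiber products and functors are derived. We write $\omega$ for the canonical line bundle of $S$, and $\Delta:S\to S\times S$ for the diagonal. Fix $r\geq1$ and one of the following settings:

\begin{itemize}
\item As in \cite{N1}, $S=\BA^2\subset\BP^2$ and $\CM$ parametrizes torsion free sheaves of rank $r$ on $\BP^2$, framed at infinity. Everything is then torus equivariant.

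\item As in \cite{N2}, $S$ is smooth and projective with an ample class $H$, and either $\omega\cong\CO$ or $c_1(\omega)\cdot H<0$. We fix $c_1$ with $\gcd(r,c_1\cdot H)=1$, and $\CM$ is the classical stack of stable sheaves with invariants $r,c_1$ and any $c_2$. Its components are trivial $\BG_m$-gerbes over smooth projective varieties, so we may treat them as varieties, one $\BG_m$-weight at a time.
\end{itemize}

In both cases $\CM$ is smooth. A torsion free sheaf which agrees with a point of $\CM$ outside a finite subset of $S$ is again a point of $\CM$.

The derived moduli stack equals $\CM$ unless $S$ is projective and $\omega\cong\CO$. In that case it is $\CM\times\BA^1[-1]$. The second factor comes from tensoring with the derived family of line bundles defined by $H^2(S,\CO)$, and $\CM$ is the locus where $\det\CF$ lies in the classical Picard stack. We then make our constructions on the derived stack, and afterwards restrict the source of each kernel to $\CM$ and project its target to $\CM$. This takes the identity, the flag functors and their compositions to the corresponding functors for $\CM$, because determinants are constant along flags (Subsection \ref{sub:functors}).

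\subsection{}
\label{sub:local}
Let $\fC_k$ be the stack of length $k$ sheaves $Q$ on $S$. For the plane, with $G=GL_k$ and $\fg=\mathfrak{gl}_k$, we have:
\begin{equation}
\label{eqn:comm}
\fC_k=\{X,Y\in\fg\ :\ [X,Y]=0\text{ in }\fg\}/G
\end{equation}
Here and below, ``$=0$ in $V$'' denotes the derived zero locus of a section of $V$.

Any finite subset of $S$ has a neighborhood with an \'etale map to $\BA^2$ which is injective on that subset. Over the open set of cycles on whose support this map is injective, $\fC_k$ is the base change of \eqref{eqn:comm} along an \'etale map of symmetric powers. The constructions we make on $\fC_k$ commute with this base change. Hence the invertibility of the resulting morphisms may be \textbf{checked on the plane}.

On $\CM\times\fC_k$ we have the perfect complexes:
$$
N_+=\RHom(\CF,Q),\qquad N_-=\RHom(Q,\CF)[1]
$$
They have rank $\pm rk$, and amplitude $[0,1]$ since $\CF$ is torsion free. Let $\fH_k$ be the stack of inclusions $\CF\supset\CF'$ of colength $k$ in $\CM$, with its maps $p^-,p^+,Q$ to $\CF,\CF',\CF/\CF'$. The map $(p^\mp,Q)$ identifies $\fH_k$ with an open substack of the total space of $N_\pm$.

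\subsection{}
\label{sub:flags}
Let $\fF_k$ be the stack of full flags $Q=Q_0\supset\dots\supset Q_k=0$, and let $\CL_i=\Gamma(Q_{i-1}/Q_i)$. Let $\fB_1=S\times B\BG_m$ be the classical truncation of $\fF_1$. Let $\fB_2$ be the classical stack of extensions of $\BC_s\otimes\CL_1$ by $\BC_s\otimes\CL_2$, with $s\in S$ varying. Both are smooth. The stack of \textbf{punctual flags} is:
$$
\fB_k=\fF_k\underset{\fF_2\times_{\fF_1}\dots\times_{\fF_1}\fF_2}{\times}\big(\fB_2\times_{\fB_1}\dots\times_{\fB_1}\fB_2\big)
$$
Let $B\subset G$ be the stabilizer of a flag, $\fb$ its Lie algebra, $\fn=\bigoplus_{i<i'}\Hom(\CL_i,\CL_{i'})$ the nilradical and $\fn'=[\fn,\fn]$. For the plane, the definition reads:
\begin{equation}
\label{eqn:flagcomm}
\fB_k=\{X,Y\in\BC\cdot\Id+\fn\ :\ [X,Y]=0\text{ in }\fn'\}/B
\end{equation}
Thus $\fB_k$ is quasi-smooth. Its tangent complex has class:
\begin{equation}
\label{eqn:tangent}
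T_S-\CO^{\oplus k}-\sum_{i<i'}\RHom(\BC_s\otimes\CL_i,\BC_s\otimes\CL_{i'})+\sum_{i=1}^{k-1}\omega^{-1}\CL_{i+1}\CL_i^{-1}
\end{equation}
The complex $\RHom(\BC_s,\BC_{s'})$ on $S\times S$ vanishes outside codimension $2$. So the $\RHom$ terms have rank $0$ and canonically trivial determinant.

For $a\in\BZ^k$ write $\CL^a=\CL_1^{a_1}\cdots\CL_k^{a_k}$. For coprime $k>0$ and $d$, let $a(k,d)$ be the sequence whose $i$-th partial sum is $\lceil id/k\rceil$. With $\pi:\fB_k\to\fC_k\times S$ the natural proper map, put:
$$
\CE_{k,d}=\pi_*\CL^{a(k,d)}
$$
By \eqref{eqn:tangent}, the dualizing complex of $\fB_k$ is $\omega^k\CL_1\CL_k^{-1}[1]$. Since $1-\lceil id/k\rceil=\lceil-id/k\rceil$ for $0<i<k$, Serre duality gives:
\begin{equation}
\label{eqn:dual}
\BD\CE_{k,d}=\CE_{k,-d}\otimes\omega^k[1]
\end{equation}

\subsection{}
\label{sub:functors}
Complexes on $\fC_k$ may depend on extra factors of $S$, which we carry along without notation. A complex $A$ on $\fC_k$ defines the functors:
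$$
x_A^\pm(c)=p^\pm_*(p^\mp,Q)^*(c\boxtimes A)
$$
For $A=\pi_*\CL^a$, these are given by the line bundle $\CL^a$ on $\fZ_k=\fH_k\times_{\fC_k}\fB_k$. By \eqref{eqn:flagcomm}, the fiber of $\fZ_k$ over $0\in\BA^2$ is the flag space of \cite{N1}, with the derived structure given by its ADHM equations. By construction $\fZ_k=\fZ_2\times_{\fZ_1}\dots\times_{\fZ_1}\fZ_2$, which is the description used in \cite{N2}.

Let $\delta$ be the determinant of the universal sheaf on $\CM\times S$. All the sheaves of a flag in $\fZ_k$ have the same determinant, because $\det\CO_\Delta$ is trivial. So tensoring with $\delta$ commutes with the flag functors. For coprime $k>0$ and $d$, define:
$$
\sP_{k,d}=\delta^k\otimes x^+_{\CE_{k,d-rk}},\qquad\sP_{-k,d}=x^-_{\CE_{k,d}}\qquad:\quad D^b(\CM)\longrightarrow D^b(\CM\times S)
$$
The twist by $(\CL_1\cdots\CL_k)^{-r}$ in the first functor is the one in \cite{N1}. A composition $\sP_u\sP_v$ takes values in $D^b(\CM\times S\times S)$. We label each factor of $S$ by the functor it comes from, regardless of the order of composition. All statements about functors are proved for their kernels.

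\begin{theorem}
\label{thm:main}
Let $u=(k,d)$ and $v=(k',d')$ be primitive vectors with $k,k'\neq0$.

(a) If $k>0$, then:
$$
\sP_{-u}\sP_u\ \cong\ \sP_u\sP_{-u}\ \oplus\ \bigoplus_{i=1}^{rk}\Id\boxtimes\Delta_*\omega^{i-k}[2i-1-rk]
$$

(b) If $kd'-k'd=1$ and $k+k'\neq0$, there is an exact triangle:
$$
\sP_v\sP_u\longrightarrow\sP_u\sP_v\longrightarrow\Delta_*(\sP_{u+v}\otimes\kappa)
$$
where, with $j=\min(|k|,|k'|)$:
$$
\kappa=\begin{cases}\CO&\text{if }kk'>0\\ \omega^{-j}[-rj]&\text{if }k<0<k'\\ \omega^{(r-1)j}[rj]&\text{if }k'<0<k\end{cases}
$$

(c) The functor $\sP_u\sP_u$ is isomorphic to its pull-back under the transposition of $S\times S$.
\end{theorem}

\begin{remark}
The functors of \cite{N1} are recovered by restricting each factor of $S$ to the origin. This replaces $\Delta_*$ by the tensor product with an exterior algebra of class $(1-q_1)(1-q_2)$. For $k=1$, part (a) is the decomposition of \cite{Z2}.

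As an example of (a), take $r=1$ and $u=(2,1)$. The flags starting at $\CO_S$ form the divisor $\BP(\Omega_S)$ in the Hilbert scheme of two points. Its conormal bundle is $\CO(2)$, and both functors use the line bundle $\CO(-1)$. So $\sP_{-u}\sP_u$ is built from the direct images of $\CO(-2)$ and $\CO[1]$, which are $\omega^{-1}[-1]$ and $\CO[1]$.
\end{remark}

\section{The Categorical Double}
\label{sec:double}

\subsection{}
\label{sub:tools}
We use ind-coherent sheaves on stacks with affine stabilizers \cite{DG,GR}. Quasi-compact direct images commute with colimits, and they satisfy the projection formula and base change against $!$-pull-backs. For a perfect complex $N$, put $K(N)=\det(N)^{-1}[\mathrm{rk}\,N]$. We need the following facts:

\begin{itemize}
\item[(F1)] If $f$ is quasi-smooth with relative tangent complex $N$, then $f^!=K(N)\otimes f^*$. If $f$ is a torsor under the total space of a complex $N$ on the base, then $f_*\CO$ has an exhaustive increasing filtration with pieces $\Sym^mN^\vee$, $m\geq0$.

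\item[(F2)] Let $i$ be a closed embedding whose normal complex $N=\BT_i[1]$ is perfect. The local cohomology of a complex $C$ along $i$ has a functorial exhaustive increasing filtration with pieces $i_*(\Sym^nN\otimes i^!C)$, $n\geq0$. It is given by the infinitesimal neighborhoods of \cite[Vol.~II, Ch.~9, \S5]{GR}.
\end{itemize}

On $\CM\times\fB_k$, the flag gives:
\begin{equation}
\label{eqn:det}
K(N_+)=\delta^k(\CL_1\cdots\CL_k)^{-r}[rk],\qquad K(N_-)=K(N_+)\otimes\omega^{-rk}[-2rk]
\end{equation}

\subsection{}
Let $\fC_{j,k-j}$ be the stack of short exact sequences whose middle term has length $k$ and whose quotient has length $j$. The map $\mu$ to $\fC_k$ is proper, and the map $\nu$ to $\fC_j\times\fC_{k-j}$ is quasi-smooth. The \textbf{Hall product} and its right adjoint, the \textbf{coproduct}, are:
$$
A*B=\mu_*\nu^*(A\boxtimes B),\qquad\Res_j=\nu_*\mu^!
$$
The first variable is always the quotient. Base change gives:
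\begin{equation}
\label{eqn:compose}
x^+_{A*B}=x^+_Bx^+_A,\qquad x^-_{A*B}=x^-_Ax^-_B
\end{equation}
Scalars act on every sheaf, so complexes on $\fC_j$ decompose by \textbf{weight}. We write $\Res_{(j,w)}$ for the summand of $\Res_j$ which has weight $w$ in the quotient variable.

The \textbf{pairing} of two complexes on $\fC_k$ is $(A,B)=R\Gamma(\fC_k,A\otimes^!B)$, a complex on the extra factors of $S$. Put $\cHom(\CE_{k,d},B)=(\BD\CE_{k,d},B)$. This is the right adjoint of the functor from complexes on $S$ to complexes on $\fC_k$ with kernel $\CE_{k,d}$. By \eqref{eqn:dual}:
\begin{equation}
\label{eqn:pair}
(\CE_{k,-d},B)=\cHom(\CE_{k,d},B)\otimes\omega^{-k}[-1]
\end{equation}

\subsection{}
For arbitrary complexes $A$ on $\fC_k$ and $B$ on $\fC_l$, it is convenient to use:
$$
\sE_A(c)=p^+_*(p^-,Q)^!(c\boxtimes A),\qquad\sF_B(c)=p^-_*(p^+,Q)^!(c\boxtimes B)
$$
Their kernels differ from those of $x^+_A$ and $x^-_B$ by the factors $K(N_\pm)$. The compositions $\sF_B\sE_A$ and $\sE_A\sF_B$ are given by the correspondences:
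$$
\fX^+_{k,l}=\{\CF_1\supset\CF\subset\CF_2\},\qquad\fX^-_{k,l}=\{\CF_1\subset\CF\supset\CF_2\}
$$
On both, let $Q_1$ be the length $k$ quotient of the descending step, $Q_2$ the length $l$ quotient of the ascending step, and $p_1,p_2$ the maps to $\CF_1,\CF_2$.

For $1\leq j\leq\min(k,l)$, consider $\fX^\pm_{k-j,l-j}\times\fC_j$. Let $R$ be the sheaf parametrized by $\fC_j$, and form $N_+,N_-$ from $\CF$ and $R$. The role of the Cartan currents is played by the complexes:
$$
\CC^\pm_{n,m}=\Sym^nN_\pm\otimes\Sym^mN_\mp^\vee\otimes K(N_\mp)
$$
which have weight $-rj\pm(n+m)$ in $R$. Define:
$$
\sG^\pm_{j,n,m}(c)=p_{2*}\Big(\CC^\pm_{n,m}\otimes g^!(c\boxtimes\Res\,A\boxtimes\Res\,B)\Big)
$$
For the sign $+$ we take $\Res_jA$, $\Res_jB$ and $g=(\CF_1;R,Q_1;R,Q_2)$. For the sign $-$ we take $\Res_{k-j}A$, $\Res_{l-j}B$ and $g=(\CF_1;Q_1,R;Q_2,R)$.

\begin{theorem}
\label{thm:double}
There is a functor $\sG$ together with two exact triangles:
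$$
\Gamma^+\longrightarrow\sG\longrightarrow\sF_B\sE_A,\qquad\qquad\Gamma^-\longrightarrow\sG\longrightarrow\sE_A\sF_B
$$
such that $\Gamma^\pm$ has an exhaustive filtration with pieces $\sG^\pm_{j,n,m}$, for $1\leq j\leq\min(k,l)$ and $n,m\geq0$. All of this is functorial in $A$ and $B$.
\end{theorem}

\begin{remark}
The two descriptions of $\sG$ correspond to the two sides of the relation $\sum a_1b_1\langle a_2,b_2\rangle=\sum\langle a_1,b_1\rangle b_2a_2$ which defines a Drinfeld double. The proof does not use the smoothness of $\CM$.
\end{remark}

\begin{proof}
Let $\fX$ be the stack of diagrams of complexes $\Sigma=(\CF_1\leftarrow\CF'\to\CF_2)$ such that $\CF_1,\CF_2\in\CM$ and the cones $Q_1,Q_2$ of the two arrows are sheaves of lengths $k,l$ on $S$. In the framed setting, the arrows must respect the framings. Such a diagram amounts to a map $\CF_1\to Q_1$ with fiber $\CF'$, and a map $Q_2[-1]\to\CF'$ whose cone is a torsion free sheaf. So $\fX$ is open in a stack which is affine over $\CM\times\fC_k\times\fC_l$.

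The push-out $\CF''$ of $\Sigma$ is a sheaf. It is an extension of $Q_2$ by $\CF_1$ and also of $Q_1$ by $\CF_2$, and there is an exact triangle:
\begin{equation}
\label{eqn:square}
\CF'\longrightarrow\CF''\longrightarrow Q_1\oplus Q_2
\end{equation}
The open locus where $\CF'$ is a sheaf is $\fX^+_{k,l}$. The open locus where $\CF''$ is torsion free is $\fX^-_{k,l}$. Define, using all of $\fX$:
$$
\sG(c)=p_{2*}(p_1,Q_1,Q_2)^!(c\boxtimes A\boxtimes B)
$$
Restriction to the two open loci gives the two triangles, where $\Gamma^\pm$ comes from local cohomology along the complements.

For a sheaf $R$ of length $j$, let $\Sigma_R=(0\leftarrow R[-1]\to0)$. For any diagram $\Sigma_0$, with middle term $\CF_0'$ and push-out $\CF_0''$, we have:
\begin{equation}
\label{eqn:spans}
\RHom(\Sigma_0,\Sigma_R)[1]=\RHom(\CF_0',R),\quad\RHom(\Sigma_R,\Sigma_0)[1]=\RHom(R,\CF_0'')[1]
\end{equation}
Let $\fS_j^+$ be the stack of exact triangles $\Sigma_0\to\Sigma\to\Sigma_R$ with $\Sigma_0\in\fX^+_{k-j,l-j}$. Let $\fS_j^-$ be the stack of exact triangles $\Sigma_R\to\Sigma\to\Sigma_0$ with $\Sigma_0\in\fX^-_{k-j,l-j}$.

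Consider the open part of $\fX$ where $\mathcal H^1(\CF')$ has length at most $j$. Over it, the classical truncation of $\fS_j^+$ is the Quot scheme of length $j$ quotients of $\mathcal H^1(\CF')$, and hence a closed substack. The same holds for $\fS_j^-$ and $\mathcal Ext^2(\CF'',\CO)$, the dual of the torsion of $\CF''$. Therefore the $\fS_j^\pm$ with $j\geq1$ stratify the complement of $\fX^\pm_{k,l}$.

A stack of extensions is the total space of $\RHom(\text{quotient},\text{sub})[1]$. Its normal complex in the stack of objects is $\RHom(\text{sub},\text{quotient})[1]$. By \eqref{eqn:spans}, the normal complex of $\fS_j^\pm$ is therefore $N_\pm$.

Let $\CY$ be the stack over $\fX^\pm_{k-j,l-j}\times\fC_j$ which records the two induced extensions $Q_1$ and $Q_2$ alone. It is a base change of $\nu\times\nu$. By \eqref{eqn:spans} and the triangle \eqref{eqn:square} for $\Sigma_0$, the map $f:\fS_j^\pm\to\CY$ is a torsor under $N_\mp$. The maps $p_1,p_2,Q_1,Q_2$ on $\fS_j^\pm$ all factor through $f$.

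Now apply (F2) to the stratum and (F1) to $f_*f^!$. The contribution of $\fS_j^\pm$ is filtered by the direct images from $\CY$ of:
$$
\CC^\pm_{n,m}\otimes(p_1,Q_1,Q_2)^!(c\boxtimes A\boxtimes B)
$$
By base change along $\nu\times\nu$, these are the complexes $\sG^\pm_{j,n,m}(c)$.
\end{proof}

\section{Fixed loci}
\label{sec:fixed}

\subsection{}
Let $\fB$ be either $\fB_k$ or the base change of $\nu:\fC_{k_1,k_2}\to\fC_{k_1}\times\fC_{k_2}$ to $\fB_{k_1}\times\fB_{k_2}$, where $k_1+k_2=k$. So $\fB$ parametrizes full flags made of one or two punctual \textbf{blocks}. It is quasi-smooth, and we again write $\pi$ for its map to $\fC_k$. With two blocks, $\pi_*\CL^a$ is the Hall product of the complexes attached to the blocks.

For $I\subset\{1,\dots,k\}$, let $\BG_m$ act with weight $1$ on the $\CL_i$ with $i\in I$ and trivially on the others. Let $\fB_I^0$ and $\fB_I^{\leq0}$ be the corresponding fixed and attracting stacks. They are open and closed in the stacks of maps from $B\BG_m$ and $\BA^1/\BG_m$ to $\fB$ (see \cite{HL}). On the plane, one obtains them by keeping the parts of weight $0$, respectively $\leq0$, of the group, the variables and the equations. Put:
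$$
\partial I=\{i\ :\ i\notin I,\ i+1\in I,\text{ and }i,i+1\text{ lie in the same block}\}
$$

\begin{lemma}
\label{lem:cells}
The complex $\Res_j\pi_*\CL^a$ has a finite filtration indexed by the subsets $I$ of size $j$, which begins with $I=\{1,\dots,j\}$. In the quotient variable, the $I$-th piece has weights at least:
$$
w_I=\sum_{i\in I}a_i+|\partial I|
$$
Its part of weight $w_I$ is the direct image from $\fB_I^0$ of:
\begin{equation}
\label{eqn:cell}
\CL^a\otimes\bigotimes_{i\in\partial I}\big(\omega^{-1}\CL_{i+1}\CL_i^{-1}[-1]\big)
\end{equation}
\end{lemma}

\begin{proof}
By base change, our complex is the direct image of the $!$-pull-back of $\CL^a$ to $\fB\times_{\fC_k}\fC_{j,k-j}$. Stratify this stack by Schubert cells, that is, by the set $I$ of steps at which the flag induced on the quotient jumps. The strata are the $\fB_I^{\leq0}$, and the one for $\{1,\dots,j\}$ is closed. The tangent complex of $\fC_{j,k-j}$ is the part of weight $\leq0$ of that of $\fC_k$. So the normal complex of each stratum has weight $1$.

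Both $\fB$ and $\fB_I^{\leq0}$ are quasi-smooth. Comparing their dualizing complexes, we see that the $!$-pull-back of $\CL^a$ to $\fB_I^{\leq0}$ is $\CL^a\otimes K(\BT_\fB^{>0})^{-1}$. By \eqref{eqn:tangent}, this is \eqref{eqn:cell}; a second block only adds more $\RHom$ terms of rank $0$ and trivial determinant.

Finally, $\fB_I^{\leq0}\to\fB_I^0$ is the total space of a complex of weight $-1$. Hence all the terms with $n+m>0$ in (F1) and (F2) have weight greater than $w_I$.
\end{proof}

\begin{proposition}
\label{prop:res}
(a) We have $\Res_{(j,w)}\CE_{k,d}=0$ whenever $w<jd/k$.

(b) Suppose $(k,d)=u+v$, where $u,v$ have positive first coordinates and $\det(u,v)=1$. Let $\DD$ be the restriction of $\CE_v\boxtimes\CE_u$ to the diagonal of $S\times S$. There is an exact triangle:
\begin{equation}
\label{eqn:top}
\DD\otimes\omega^{-1}[-2]\stackrel\phi\longrightarrow\DD\stackrel\iota\longrightarrow\Res_v\,\CE_{u+v}
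\end{equation}

(c) The complex $\CE_{k,d}$ is nonzero.
\end{proposition}

\begin{proof}
Put $c_i=\lceil id/k\rceil-id/k$. As $i$ runs over $1,\dots,k-1$, so does $kc_i$. For $a=a(k,d)$ we have $a_i=d/k+c_i-c_{i-1}$, and so:
\begin{equation}
\label{eqn:height}
w_I-\frac{|I|d}k=\sum_{i\in I,\ i+1\notin I}c_i+\sum_{i\notin I,\ i+1\in I}(1-c_i)
\end{equation}
with both sums over $0<i<k$. This proves (a).

Write $v=(l,e)$, so that $e-ld/k=1/k$. The right hand side of \eqref{eqn:height} equals $1/k$ only when it has a single term. This happens exactly for $I=\{1,\dots,l\}$ and $I=\{k-l+1,\dots,k\}$. For both, $\fB_I^0=\fB_l\times_S\fB_{k-l}$.

The parallelogram spanned by $u$ and $v$ has no lattice points except its vertices. Therefore $a(u+v)$ is the concatenation $(a(v),a(u))$, and lowering its $(k-l)$-th partial sum by $1$ gives $(a(u),a(v))$. By \eqref{eqn:cell}, the two subsets contribute $\DD$ and $\DD\otimes\omega^{-1}[-1]$. This proves (b).

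Every primitive $(k,d)$ with $k\geq2$ has a decomposition as in (b). A nonzero bounded complex is not isomorphic to a shifted twist of itself, so (c) follows from \eqref{eqn:top} by induction on $k$.
\end{proof}

\section{The Commuting Stack}
\label{sec:plane}

\subsection{}
In this section $S=\BA^2$ unless stated otherwise. Complexes are equivariant for the torus $T=\BC^*\times\BC^*$ which scales $X$ and $Y$, and we forget extra factors of $S$ by direct image. We write $\Hom$ for the sum of the morphism spaces over all degrees and all characters of $T$.

Splitting off traces gives $\fC_k=\fC_k^0\times S\times\BA^1[-1]$, where $\fC_k^0$ is defined by \eqref{eqn:comm} with $\fg=\mathfrak{sl}_k$ and the same group $G$. Accordingly:
$$
\CE_{k,d}=\CE^0_{k,d}\boxtimes\CO_S\boxtimes\BC
$$
The endomorphism ring of the last factor is $\BC[\tau]$. Here $\tau$ has degree $2$ and the same $T$-character as $\omega^{-1}$.

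We recall two facts about zero loci. Let $\sigma$ be a section of a vector bundle $V$ on a smooth stack $\CY$. For a bounded coherent complex $A$ on its zero locus, let $\underline A$ be the direct image on $\CY$. Let $f:\CY'\to\CY$ be a proper map from a smooth stack, $V'\subset f^*V$ a subbundle containing $f^*\sigma$, and $g$ the induced map of zero loci.

\begin{itemize}
\item[(F3)] The complex $\underline{g^!A}$ has a filtration, finite in each cohomological degree, with pieces $f^!\underline A\otimes\Sym^n(f^*V/V')[-2n]$. To see this, resolve the Koszul algebra of $V'$ over that of $f^*V$ by adjoining $(f^*V/V')^\vee$ in degree $-2$.

\item[(F4)] Koszul duality (\cite{I}, \cite{Hi}, \cite[\S2.3--2.4]{T}) is an equivalence $A\mapsto\underline A\otimes\Sym V$, with twisted differential, onto graded matrix factorizations of the function $\sigma$ on the total space of $V^\vee$. Restricting to the zero section recovers $\underline A$. For a line bundle $L$ on $\CY'$, the complex $g_*L$ goes to the direct image of $L\otimes\det(V')^{-1}$ from $(V')^\perp$, up to a shift.
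\end{itemize}

\subsection{}
Let $A$ be a bounded coherent complex of weight $d$ on $\fC_k$ or $\fC_k^0$. Let $A_0$ be the cohomology of the fiber of $\underline A$ at the origin. Because of the grading by $T$, $\underline A$ is represented by a finite minimal complex $\CO\otimes A_0$. Let $\lambda_j$ be the cocharacter which scales $\CL_1,\dots,\CL_j$. We call $A$ \textbf{balanced} if, for all $0<j<k$, the weights of $\lambda_j$ on $A_0$ lie in:
\begin{equation}
\label{eqn:window}
\Big[\frac{jd}k-j(k-j),\ \frac{jd}k+j(k-j)\Big]
\end{equation}
This is the condition which defines the quasi-BPS categories of \cite{PT1}. It is preserved by cones and by $\BD$.

\begin{lemma}
\label{lem:balanced}
A complex $A$ on $\fC_k$ as above is balanced if and only if $\Res_{(j,w)}A=0$ whenever $w<jd/k$. In particular, $\CE_{k,d}$ and $\CE^0_{k,d}$ are balanced.
\end{lemma}

\begin{proof}
We have $\fC_{j,k-j}=\{X,Y\in\fp:[X,Y]=0\text{ in }\fp\}/P$, where $\fp=\fl\oplus\fu$ is parabolic and $\lambda_j$ has weight $-1$ on $\fu$. By (F3), the complex on $\fl^2$ underlying $\Res_jA$ has a filtration with associated graded:
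$$
\underline A|_{\fl^2}\otimes\det(\fg/\fp)\otimes\Sym(\fg/\fp)\otimes\Sym(\fu^\vee)^{\otimes2}\otimes\Lambda(\fu^\vee)
$$
up to shifts. The last factor computes the cohomology of the unipotent radical. So the lowest weight is $j(k-j)$ plus the lowest weight of $A_0$. It does occur, since the corresponding summand is a nonzero minimal complex.

Thus the condition on $\Res_j$ is the lower bound in \eqref{eqn:window}. The upper bound for $j$ is equivalent to the lower bound for $k-j$. The last claim follows from Proposition \ref{prop:res}(a).
\end{proof}

\begin{theorem}
\label{thm:local}
Let $k>0$ and $d$ be coprime.

(a) We have $\Hom(\CE^0_{k,d},\CE^0_{k,d})=\BC$. Hence $\Hom(\CE_{k,d},\CE_{k,d})=\BC[S][\tau]$.

(b) Let $A$ be a balanced complex of weight $d$ on $\fC_k$. If $\Hom(\CE_{k,d},A)=0$ or $\Hom(A,\CE_{k,d})=0$, then $A=0$.
\end{theorem}

\begin{remark}
Step 3 below adapts the weight count behind the support lemma of \cite{PT2}. The use of Hodge theory in Step 4 was suggested by \cite{Ma}, but we only need Deligne's degeneration theorem.
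\end{remark}

\begin{proof}
Assume $k\geq2$, as the case $k=1$ is clear. Let $\fg$ be either $\mathfrak{sl}_k$ or $\mathfrak{gl}_k$, and write $a=a(k,d)$. Let $\CE^0$ be the direct image of $\CL^a$ from $\{X,Y\in\fn:[X,Y]=0\text{ in }\fn'\}/B$. For $\fg=\mathfrak{gl}_k$, this is the Koszul complex of the two coordinates of $S$ acting on $\CE_{k,d}$. We ignore shifts and characters of $T$.

\medskip\noindent\textbf{Step 1: exchanging two matrices.} Apply (F4) twice to the function:
$$
\tr Z[X,Y]=\tr Y[Z,X]
$$
on $\fg^3$, first with $Z$ and then with $Y$ as the fiber variable. The two gradings differ by a cocharacter of $T$. So we obtain an equivalence $A\mapsto A'$ onto the $T$-equivariant derived category of:
$$
\fC'=\{Z,X\in\fg\ :\ [Z,X]=0\text{ in }\fg\}/G
$$
It preserves $\Hom$ and the $G$-module $A_0$.

Let $\fh=(\fn')^\perp$ be the space of Hessenberg matrices. Modulo $\fb$, its coordinates are $z_i\in\Hom(\CL_{i+1},\CL_i)$ for $0<i<k$. The matrix factorization of $\CE^0$ is the direct image of $\CL^a\det(\fn')^{-1}$ from $\{X,Y\in\fn,\ Z\in\fh\}/B$. Since $\fn=\fb^\perp$, it follows that $(\CE^0)'=g_*\CN$, where:
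$$
g:\fB'=\{Z\in\fh,\ X\in\fn\ :\ [Z,X]=0\text{ in }\fb\}/B\longrightarrow\fC',\qquad\CN=\CL^a\CL_k\CL_1^{-1}
$$

\medskip\noindent\textbf{Step 2: cyclic vectors.} Let $A$ be balanced of weight $d$. By adjunction, $\Hom(\CE^0,A)$ is the cohomology of $\CN^{-1}\otimes g^!A'$ on $\fB'$. We claim that it is unchanged if we invert $z_1,\dots,z_{k-1}$ one at a time.

By (F3), the underlying complex on $(\fh\times\fn)/B$ is built from the free modules on:
$$
A_0\otimes\CL^{-a}\otimes\det(\fn)^{-1}\otimes\Sym^n(\fg/\fb)
$$
The weights of $\lambda_j$ on $A_0$ are integers, hence at least $\lceil jd/k\rceil-j(k-j)$. So the displayed spaces have $\lambda_j$-weights $\geq0$. All coordinate functions have weight $\geq0$ except $z_j$, which has weight $-1$, and the other $z_i$ have weight $0$. The cone of inverting $z_j$ only involves negative powers of $z_j$, so its weights are positive. Since $\fn^\vee$ has weights $\geq0$, this cone has no $B$-cohomology. This proves the claim.

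Let $\fh^\circ$ and $\fB^\circ\subset\fB'$ be the loci where all $z_i\neq0$. There the flag is $\langle\xi\rangle\subset\langle\xi,Z\xi\rangle\subset\cdots$ for a cyclic vector $\xi$. Thus $\fh^\circ/B\to\fg/G$ is smooth, and $\fh^\circ/B=\fc\times B\BG_m$, where $\fc$ is the affine space of companion matrices in $\fg$.

On $\fh^\circ$ the map $\ad_Z:\fn\to\fb$ is injective, because a matrix which commutes with $Z$ and kills $\xi$ is zero. Dually, $\ad_Z:\fg/\fn\to\fg/\fb$ is surjective. Hence $\fB^\circ$ has classical truncation $\fc\times B\BG_m$, with $X=0$, and $g$ is quasi-smooth on $\fB^\circ$. Its relative dualizing line bundle has weight $0$, so it is trivial. We conclude that:
\begin{equation}
\label{eqn:whit}
\Hom(\CE^0,A)=H^*(\fB^\circ,\CN^{-1}\otimes g^*A')
\end{equation}
In particular, this is nonzero if the support of $A'$ contains a point $(Z,0)$ with $Z$ regular.

\medskip\noindent\textbf{Step 3: supports.} Let $A\neq0$ be balanced of weight $d$, and let $\Sigma\subset\fg^2$ be the support of $A'$. If $(Z,X)\in\Sigma$ then $(Z,0)\in\Sigma$, by $T$-equivariance. Take any $(Z,0)\in\Sigma$ for which $\ad_Z$ has maximal rank. We claim that $Z$ is a single Jordan block.

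If not, $Z$ commutes with a conjugate $\lambda$ of some $\lambda_j$. Let $\fg^\pm$ be the weight $\pm1$ spaces of $\lambda$, which have dimension $\eta=j(k-j)$. Inside $\fg^\pm$, choose a complement $\fs^\pm$ to the image of $\ad_Z$ and a complement $\fm^\pm$ to its kernel. Put:
$$
U=(Z+\fs^++\fs^-)\times(\fm^++\fm^-)\ \cong\ U^+\oplus U^-,\qquad\dim U^\pm=\eta
$$
Suppose that $(Z+s^++s^-,X)\in U\cap\Sigma$ is close to $(Z,0)$. The operator $\ad_{Z+s^++s^-}$ has the same rank as $\ad_Z$, by maximality and semicontinuity. So its image is close to that of $\ad_Z$, and meets $\fs^++\fs^-$ trivially. But applying it to the generator of $\lambda$ gives $s^--s^+$. Hence $s^\pm=0$, and then $[Z,X]=0$ forces $X=0$.

Thus $(Z,0)$ is isolated in $U\cap\Sigma$, and $\underline{A'}|_U$ has a nonzero direct summand $M$ supported at this point. The cohomology of $M$ is a summand of the local cohomology of $\underline{A'}|_U$ along $U^-$, and also along $U^+$. The local cohomology of $\CO_U$ has weights $\geq\eta$ in the first case and $\leq-\eta$ in the second. By \eqref{eqn:window}, every weight of the cohomology of $M$ equals $jd/k$. This is not an integer, so the claim follows.

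By \eqref{eqn:whit} we get $\Hom(\CE^0,A)\neq0$, and so $\Hom(\CE_{k,d},A)\neq0$. Applying this to $\BD A$ and using \eqref{eqn:dual} completes the proof of (b).

\medskip\noindent\textbf{Step 4: Hodge theory.} Take $\fg=\mathfrak{sl}_k$. Let $J$ be the variety of pairs consisting of $Z\in\fc$ and a flag for which $Z$ is Hessenberg:
$$
J\times B\BG_m=\fh^\circ/B\times_{\fg/G}\fh/B
$$
It is projective over $\fc$ and smooth over $\fh/B$. So $J$ is smooth, and the divisors $D_i=\{z_i=0\}$ form a normal crossing divisor $D$.

Divide all groups by the center of $G$. The tangent complex of $\fg/G$ is then $[\fg\to\fg]$, with differential $\ad_Z$. The logarithmic tangent complex of $\fh/B$ is $[\fn\to\fb]$, because $\fb/\fn$ maps isomorphically onto the span of the fields $z_i\partial/\partial z_i$. These are also the complexes which define $\fC'$ and $\fB'$ over $\fg/G$ and $\fh/B$. Hence $\fB^\circ\times_{\fC'}\fB'$ is the total space of $T_J(-\log D)[-1]$. Base change in \eqref{eqn:whit} gives an isomorphism of $\BC[\fc]$-modules:
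\begin{equation}
\label{eqn:hodge}
\Hom(\CE^0,\CE^0)=\bigoplus_{p,q}H^q\big(J,\Omega_J^p(\log D)\otimes\CN\big)
\end{equation}
By Step 3, this module is supported at the nilpotent matrix $0\in\fc$.

We have $\CO(D_i)=\CL_i\CL_{i+1}^{-1}$, and $\CL_1\cdots\CL_k$ is trivial on $J$. The exponents of $\CN$ have partial sums $\lfloor id/k\rfloor$. Therefore $\CN^{-k}=\CO(\sum m_iD_i)$, where $0<m_i<k$ is the remainder of $id$ modulo $k$. So $\CN$ is the canonical extension, with residues in $[0,1)$, of a rank one local system $\BL$ of finite order on $J^\circ=J\setminus D$.

Choose a smooth projective compactification $\bar J$ of $J$ which maps to $\BP^{k-1}\supset\fc$, such that $\bar D=\bar J\setminus J^\circ$ has normal crossings. Let $\bar\CN$ be the canonical extension to $\bar J$. The degeneration of the logarithmic Hodge spectral sequence for cyclic covers (\cite{De}, \cite[\S3]{EV}) states that:
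$$
\sum_{p,q}\dim H^q\big(\bar J,\Omega^p_{\bar J}(\log\bar D)\otimes\bar\CN\big)=\dim H^*(J^\circ,\BL)
$$
The direct images of these sheaves on $\BP^{k-1}$ are supported on the disjoint union of $0$ and the hyperplane at infinity. So \eqref{eqn:hodge} is a direct summand of their cohomology, and has dimension at most $\dim H^*(J^\circ,\BL)$.

Now $J^\circ$ consists of pairs $(Z,\langle\xi\rangle)$ with $\xi$ cyclic. As $\gcd(k,d)=1$, the local system $\BL$ comes from a faithful character of the $\mu_k$-cover $\{\det(\xi,Z\xi,\dots,Z^{k-1}\xi)=1\}$. Suppose the eigenvalues of $Z$ have multiplicities $k_1,\dots,k_t$. The fiber over $Z$ is the product of $(\BC^*)^{t-1}$ and an affine space. If $t>1$, the monodromy along the loop which scales the first generalized eigenspace is the $k_1$-th power of a primitive $k$-th root of unity. It is nontrivial, so such a fiber contributes nothing to $H^*_c(J^\circ,\BL^\vee)$.

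The remaining fiber is $\BA^{k-1}$. By Poincar\'e duality, $\dim H^*(J^\circ,\BL)=1$. Since $\CE^0\neq0$ by Proposition \ref{prop:res}(c), part (a) follows.
\end{proof}

\subsection{}
We can now determine the map $\phi$ in \eqref{eqn:top}. Let $u,v$ be as in Proposition \ref{prop:res}(b). On any surface, the composition $\CE_v\boxtimes\CE_u\to\Delta_*\DD\to\Delta_*\Res_v\CE_{u+v}$ is adjoint to a map:
$$
\beta:\CE_v*\CE_u\longrightarrow\Delta_*\CE_{u+v}
$$

\begin{proposition}
\label{prop:top}
(a) On the plane, $\beta$ induces an isomorphism:
$$
\Hom(\CE_{u+v},\CE_{u+v})\cong\Hom(\CE_v*\CE_u,\CE_{u+v})
$$

(b) On any $S$, taking $\cHom$ in the first and second variable respectively, we have:
$$
\cHom(\CE_v,\Res_v\CE_{u+v})\cong\Delta_*\CE_u,\qquad\cHom(\CE_u,\Res_v\CE_{u+v})\cong\Delta_*\CE_v
$$
\end{proposition}

\begin{proof}
Let $\tau_1,\tau_2$ be the operators $\tau$ of $\CE_v,\CE_u$. By Theorem \ref{thm:local}(a):
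$$
\Hom(\CE_v\boxtimes\CE_u,\DD)=\BC[S][\tau_1,\tau_2],\qquad\Hom(\DD,\DD)=\BC[S][\tau_1,\tau_2]\otimes\Lambda(\theta_1,\theta_2)
$$
where the degree $1$ classes $\theta_i$ span the normal directions to the diagonal. By $T$-equivariance, $\phi=\alpha_1\tau_1+\alpha_2\tau_2+\gamma\theta_1\theta_2$ for constants $\alpha_1,\alpha_2,\gamma$. The $\theta_i$ act by zero on the first space, which is even. So \eqref{eqn:top} gives an embedding:
\begin{equation}
\label{eqn:embed}
\BC[S][\tau_1,\tau_2]/(\alpha_1\tau_1+\alpha_2\tau_2)\ \subset\ \Hom(\CE_v*\CE_u,\CE_{u+v}),\qquad1\mapsto\beta
\end{equation}

By (F4), the invariant polynomials in $Z$ act on every complex and commute with all morphisms. We normalize $\tau$ so that $\tr Z=k\tau$. Then $\tr Z^2$ acts on $\CE_{k,d}$ as $k\tau^2$, since the difference acts through $\Ext^4(\CE^0_{k,d},\CE^0_{k,d})=0$. On a Hall product $Z$ is block triangular, so $\tr Z$ and $\tr Z^2$ are the sums of the corresponding operators of the factors. If $l$ is the first coordinate of $v$, the right hand side of \eqref{eqn:embed} is therefore killed by:
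$$
l\tau_1^2+(k-l)\tau_2^2-\frac{(l\tau_1+(k-l)\tau_2)^2}k=\frac{l(k-l)}k(\tau_1-\tau_2)^2
$$
This forces $\alpha_1=-\alpha_2\neq0$. Then $\phi$ acts injectively, \eqref{eqn:embed} is an equality, and both sides are freely generated by $\beta$ over $\BC[S][\tau]$. This proves (a).

For (b), the unit $\CO_\Delta\to\cHom(\CE_v,\CE_v)$ and $\iota$ give maps:
$$
\Delta_*\CE_u\longrightarrow\cHom(\CE_v,\DD)\longrightarrow\cHom(\CE_v,\Res_v\CE_{u+v})
$$
We check on the plane that the composition is invertible. The middle term is $\bigoplus_{n\geq0}\tau_1^n\CE_u$. On it $\phi$ acts as $\alpha_1\tau_1$ plus an endomorphism of $\CE_u$. Filtering by $n$, we see that $\phi$ maps isomorphically onto the quotient by the summand $n=0$. So that summand maps isomorphically to the cone of $\phi$. The second isomorphism follows in the same way from $\alpha_2\neq0$.
\end{proof}

\begin{lemma}
\label{lem:tau}
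On any $S$, there is a map $\tau:\CE_{k,d}\otimes\omega^{-1}[-2]\to\CE_{k,d}$ whose powers, applied to the unit, give an isomorphism:
$$
\bigoplus_{n\geq0}\Delta_*\omega^{-n}[-2n]\cong\cHom(\CE_{k,d},\CE_{k,d})
$$
\end{lemma}

\begin{proof}
For the plane this is Theorem \ref{thm:local}(a). In general, that theorem shows that the cohomology sheaves of the right hand side are line bundles on the diagonal. So it suffices to find a global map which agrees with the $\tau$ of the plane over each point of $S$.

Let $\mathrm{Aut}=GL_2\ltimes\mathrm{Aut}_1$ be the automorphism group of the pointed formal disc of dimension $2$. The complex $\CE_{k,d}$ is supported on pairs $(Q,s)$ such that $Q$ is concentrated at $s$. Through the $\mathrm{Aut}$-torsor of formal coordinates on $S$, it is induced from its fiber $E$ over the origin of the plane. So we need to lift $\tau$ to an $\mathrm{Aut}$-equivariant class.

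Give the coordinate functions dilation weight $1$. By Theorem \ref{thm:local}(a), $\Ext^*(E,E)=\Lambda(T_0\BA^2)\otimes\BC[\tau]$, so $\Ext^i(E,E)$ has dilation weight $-i$. The $p$-cochains of the Lie algebra of $\mathrm{Aut}_1$ have weights $\leq-p$, and $\omega_0$ has weight $2$. Hence:
$$
H^p\big(\mathrm{Aut},\Ext^i(E,E)\otimes\omega_0\big)=0\qquad\text{for }p+i>2
$$
The class $\tau\in\Ext^2(E,E)\otimes\omega_0$ is $GL_2$-invariant, and $\mathrm{Aut}_1$ acts trivially on a space of a single weight. By the displayed vanishing, $\tau$ survives in the spectral sequence which computes equivariant $\Ext$.
\end{proof}

\section{The Elliptic Hall Relations}
\label{sec:proof}

\subsection{}
We start with the relations inside one half, which already hold on $\fC_k\times S\times S$. In the next statement all vectors have positive first coordinate.

\begin{proposition}
\label{prop:half}
(a) If $\det(u,v)=1$, there is an exact triangle:
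$$
\CE_u*\CE_v\stackrel\rho\longrightarrow\CE_v*\CE_u\stackrel\beta\longrightarrow\Delta_*\CE_{u+v}
$$

(b) The complex $\CE_u*\CE_u$ is isomorphic to its pull-back under the transposition of $S\times S$.
\end{proposition}

\begin{proof}
Put $u+v=(k,d)$ and $h(j,w)=kw-dj$, so that $h(u)=-1$ and $h(v)=1$. Apply Lemma \ref{lem:cells} to either Hall product. The vector $(|I|,w_I)$ is a sum of contributions from the two blocks. By \eqref{eqn:height}, these lie on or above the segments $[0,u]$ and $[0,v]$.

Since $h$ takes integer values, the $u$-block contributes $h\geq0$ unless it is contained in $I$, in which case it contributes $-1$. The $v$-block contributes $h\geq1$ unless it is disjoint from $I$. So for both Hall products, the only nonzero summand $\Res_{(j,w)}$ with $h(j,w)<0$ is $\Res_u$, and \eqref{eqn:cell} gives:
$$
\Res_u(\CE_u*\CE_v)\ \cong\ \CE_u\boxtimes\CE_v\ \cong\ \Res_u(\CE_v*\CE_u)
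$$
Let $\rho$ be adjoint to the second isomorphism, and let $C$ be its cone. We have $\Res_u\CE_{u+v}=0$, so there are no maps of any degree from $\CE_u*\CE_v$ to $\Delta_*\CE_{u+v}$. Hence $\beta$ factors uniquely through a map $\bar\beta:C\to\Delta_*\CE_{u+v}$.

We check on the plane that $\bar\beta$ is invertible. By construction $\Res_u(\rho)$ has a right inverse. It is a scalar by Theorem \ref{thm:local}(a), so it is invertible. By Lemma \ref{lem:balanced}, $C$ is balanced, and therefore so is the cone of $\bar\beta$. We have $\Hom(C,\CE_{u+v})=\Hom(\CE_v*\CE_u,\CE_{u+v})$. By Proposition \ref{prop:top}(a), the cone of $\bar\beta$ thus has no maps to $\CE_{u+v}$. It vanishes by Theorem \ref{thm:local}(b), which proves (a).

For (b), let $\CE^1,\CE^2$ be the copies of $\CE_u$ attached to the two factors of $S$. Put $M=\CE^1*\CE^2$ and $M'=\CE^2*\CE^1$. Away from the diagonal the two supports are disjoint, so $M\cong M'$ there.

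By Lemma \ref{lem:cells} and \eqref{eqn:height}, both $\Res_uM$ and $\Res_uM'$ are extensions of $\CE^1\boxtimes\CE^2$ and $\CE^2\boxtimes\CE^1$, in some order. Let $H_{ab}$ be the complex of morphisms from $\CE^a$ to $\CE^b$ relative to $S\times S$. The complex of relative morphisms from $M$ or $M'$ to $M$ or $M'$ is then an extension of $H_{11}\otimes H_{22}$ and $H_{12}\otimes H_{21}$.

By Theorem \ref{thm:local}(a), $H_{11}\otimes H_{22}$ has locally free cohomology in degrees $\geq0$. The complexes $H_{12}$ and $H_{21}$ are locally $\CO_\Delta[-2]\otimes\BC[\tau]$, so their tensor product lies in degrees $\geq2$. In both cases the local cohomology along the diagonal vanishes in degrees $\leq1$. Hence morphisms among $M$ and $M'$ extend uniquely across the diagonal. This applies to the isomorphism above and to its inverse.
\end{proof}

Applying $x^+$ to part (a) gives the triangle conjectured in \cite{N2}. Applying $x^+$ and $x^-$, and using \eqref{eqn:compose}, gives Theorem \ref{thm:main}(c) and the case $kk'>0$ of Theorem \ref{thm:main}(b). For $x^+$ we use that the shear $(k,d)\mapsto(k,d-rk)$ preserves determinants. For $x^-$, both the order of composition and the sign of the determinant are reversed.

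\subsection{}
\label{sub:mixed}
Now let $u=(k,d)$ and $v=(-l,e)$ be primitive, with $k,l>0$. By \eqref{eqn:det}:
$$
\sP_u=\sE_A[-rk],\quad\sP_v=\sF_B\otimes\delta^{-l}\omega^{rl}[rl],\qquad\text{where }A=\CE_{k,d},\ B=\CE_{l,e+rl}
$$
We twist the triangles of Theorem \ref{thm:double} by the same factors, keeping the notation:
\begin{equation}
\label{eqn:two}
\Gamma^+\stackrel{\iota^+}\longrightarrow\sG\longrightarrow\sP_v\sP_u,\qquad\qquad\Gamma^-\stackrel{\iota^-}\longrightarrow\sG\longrightarrow\sP_u\sP_v
\end{equation}
The definition of $\sG^\pm_{j,n,m}$ includes cohomology over $\fC_j$, so only the part of weight $0$ in $R$ contributes. By Proposition \ref{prop:res}(a), the weights which occur are:
\begin{equation}
\label{eqn:bounds}
\geq\Big\lceil\frac{jd}k\Big\rceil+\Big\lceil\frac{je}l\Big\rceil+n+m\ \text{ for }+,\qquad\leq\Big\lfloor\frac{jd}k\Big\rfloor+\Big\lfloor\frac{je}l\Big\rfloor-n-m\ \text{ for }-
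\end{equation}

In the cases below, only pieces with $j=\min(k,l)$ and $n=m=0$ survive. For such a piece, one of the two complexes being paired is a direct image from $\fB_j$. By the projection formula, we may evaluate $\CC^\pm_{0,0}=K(N_\mp)$ using \eqref{eqn:det}. Its factor $(\CL_1\cdots\CL_j)^{-r}$ cancels the corresponding twist in $B$. What remains is the pairing over $\fC_j$ of the coproducts of $\CE_{k,d}$ and $\CE_{l,e}$. It acts with the normalization of the functors $\sP_{k-l,\bullet}$ (as a multiple of the identity if $k=l$), further twisted by:
\begin{equation}
\label{eqn:twist}
[-rj]\ \text{ for }+,\qquad\qquad\omega^{rj}[rj]\ \text{ for }-
\end{equation}

\subsection{}
We now prove the remaining cases of Theorem \ref{thm:main}(b). Assume $k\neq l$, and suppose first that $\det(u,v)=ke+ld=-1$. Then $jd/k+je/l=-j/(kl)<0$, so $\Gamma^-=0$ by \eqref{eqn:bounds}. For $0<j<\min(k,l)$, the first bound in \eqref{eqn:bounds} is at least:
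$$
\frac1k+\frac1l-\frac j{kl}>0
$$
For $j=\min(k,l)$ it equals $n+m$. So $\Gamma^+$ consists of a single piece.

If $l<k$, this piece pairs $\CE_{l,e}$ with $\Res_{(l,-e)}\CE_{k,d}$. If $k<l$, it pairs $\CE_{k,d}$ with $\Res_{(k,-d)}\CE_{l,e}$. Both coproducts are of the form \eqref{eqn:top}. By \eqref{eqn:pair} and the first isomorphism of Proposition \ref{prop:top}(b), the pairing is $\Delta_*\CE_{|k-l|,d+e}\otimes\omega^{-j}[-1]$. With \eqref{eqn:twist}, the first triangle of \eqref{eqn:two} rotates to:
$$
\sP_u\sP_v\longrightarrow\sP_v\sP_u\longrightarrow\Delta_*\big(\sP_{u+v}\otimes\omega^{-j}[-rj]\big)
$$
This is the assertion for the positive basis $(v,u)$.

If $\det(u,v)=1$, the same estimates show that $\Gamma^+=0$ and that $\Gamma^-$ consists of the piece with $j=\min(k,l)$ and $n=m=0$. Now $R$ is the subsheaf, so we use the second isomorphism of Proposition \ref{prop:top}(b). This gives:
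$$
\sP_v\sP_u\longrightarrow\sP_u\sP_v\longrightarrow\Delta_*\big(\sP_{u+v}\otimes\omega^{(r-1)j}[rj]\big)
$$
and completes the proof of (b).

\subsection{}
It remains to prove Theorem \ref{thm:main}(a), so let $v=-u$. By coprimality, \eqref{eqn:bounds} leaves only the pieces with $j=k$ and $n=m=0$. From now on all kernels are taken on the smooth space $\CM\times\CM\times S\times S$, for a fixed value of $c_2$. Let $\CI_i$ be the kernel of $\Id\boxtimes\Delta_*\omega^{i-k}[2i-1-rk]$, which is a shifted line bundle on the diagonal. By \eqref{eqn:pair}, \eqref{eqn:twist} and Lemma \ref{lem:tau}:
$$
\Gamma^+=\bigoplus_{i\leq0}\CI_i,\qquad\qquad\Gamma^-=\bigoplus_{i\leq rk}\CI_i
$$
We have to cancel these infinite sums against each other.

By functoriality in $A$, the operator $\tau$ acts on both triangles \eqref{eqn:two}; we omit its twist and shift from the notation. On $\Gamma^\pm$ it takes each $\CI_i$ isomorphically to $\CI_{i-1}$. So $\tau^N$ has a left inverse $\tau^{-N}$ there, which kills the top $N$ summands. The kernels $\sK^+$ of $\sP_{-u}\sP_u$ and $\sK^-$ of $\sP_u\sP_{-u}$ are bounded coherent complexes on a smooth variety. Hence $\tau^N=0$ on both for some $N$.

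The connecting map $\partial:\sK^-[-1]\to\Gamma^-$ satisfies $\tau^N\partial=\partial\tau^N=0$. Therefore $\partial=0$, and $\iota^-$ is a split monomorphism. Since $\tau^N$ vanishes on $\sK^-$, on $\sG$ it factors as:
$$
\tau^N=\iota^-\sigma',\qquad\sigma':\sG\longrightarrow\Gamma^-
$$
Cancelling $\iota^-$ shows that $\sigma'$ commutes with $\tau$ and that $\sigma'\iota^-=\tau^N$. So $\sigma=\tau^{-N}\sigma'$ is a retraction of $\iota^-$. It is the projection for a decomposition $\sG\cong\Gamma^-\oplus\sK^-$.

The maps $\iota^\pm$ induce isomorphisms on cohomology sheaves in all large degrees, because $\sK^\pm$ are bounded. Thus $\sigma'\iota^+$ induces an isomorphism from the cohomology sheaf of $\CI_i$ to that of $\CI_{i-N}$ for $i\ll0$. As it commutes with $\tau$, it does so for every $i\leq0$. It follows that the composition:
$$
\Gamma^+\stackrel{\iota^+}\longrightarrow\sG\stackrel\sigma\longrightarrow\Gamma^-\stackrel{\mathrm{pr}}\longrightarrow\bigoplus_{i\leq0}\CI_i
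$$
is an isomorphism. So the cone of $\iota^+$ is isomorphic to the fiber of $\mathrm{pr}\circ\sigma$:
$$
\sK^+\ \cong\ \sK^-\oplus\CI_1\oplus\dots\oplus\CI_{rk}
$$
This is (a), and Theorem \ref{thm:main} is proved. \qed

\begin{thebibliography}{BLM}

\bibitem[Ba]{Ba} V. Baranovsky, \emph{Moduli of sheaves on surfaces and action of the oscillator algebra}, J. Differential Geom. 55 (2000).

\bibitem[BLM]{BLM} R. Bezrukavnikov, I. Losev, X. Ma, \emph{On the elliptic Hall category}, arXiv:2610.33992.

\bibitem[BS]{BS} I. Burban, O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).

\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DPS]{DPS} D.-E. Diaconescu, M. Porta, F. Sala, \emph{Cohomological Hall algebras, their categorification, and their representations via torsion pairs}, arXiv:2207.08926.

\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

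\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem[FT]{FT} B. Feigin, A. Tsymbaliuk, \emph{Equivariant $K$-theory of Hilbert schemes via shuffle algebra}, Kyoto J. Math. 51 (2011).

\bibitem[GR]{GR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry}, Vols. I and II, AMS, 2017.

\bibitem[GN]{GN} E. Gorsky, A. Negu\c t, \emph{The trace of the affine Hecke category}, arXiv:2201.07144.

\bibitem[Gr]{Gr} I. Grojnowski, \emph{Instantons and affine algebras I}, Math. Res. Lett. 3 (1996).

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{Remarks on $\Theta$-stratifications and derived categories}, arXiv:1502.03083.

\bibitem[Hi]{Hi} Y. Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models}, Compos. Math. 153 (2017).

\bibitem[I]{I} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

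\bibitem[Ma]{Ma} X. Ma, \emph{Rational Cherednik algebras and torus knot invariants}, arXiv:2407.00971.

\bibitem[Na]{Na} H. Nakajima, \emph{Heisenberg algebra and Hilbert schemes of points on projective surfaces}, Ann. of Math. 145 (1997).

\bibitem[N1]{N1} A. Negu\c t, \emph{Moduli of flags of sheaves and their $K$-theory}, Algebr. Geom. 2 (2015), arXiv:1209.4242.

\bibitem[N2]{N2} A. Negu\c t, \emph{Hecke correspondences for smooth moduli spaces of sheaves}, Publ. Math. IH\'ES 135 (2022).

\bibitem[PT1]{PT1} T. P\u adurariu, Y. Toda, \emph{Categorical and $K$-theoretic Donaldson--Thomas theory of $\BC^3$ (part I)}, arXiv:2207.01899.

\bibitem[PT2]{PT2} T. P\u adurariu, Y. Toda, \emph{Categorical and $K$-theoretic Donaldson--Thomas theory of $\BC^3$ (part II)}, arXiv:2209.05920.

\bibitem[PS]{PS} M. Porta, F. Sala, \emph{Two-dimensional categorified Hall algebras}, J. Eur. Math. Soc. 25 (2023).

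\bibitem[SV]{SV} O. Schiffmann, E. Vasserot, \emph{The elliptic Hall algebra and the $K$-theory of the Hilbert scheme of $\BA^2$}, Duke Math. J. 162 (2013).

\bibitem[T]{T} Y. Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Math. 2350, Springer, 2024.

\bibitem[Z1]{Z1} Y. Zhao, \emph{A categorical quantum toroidal action on the Hilbert schemes}, arXiv:2009.11267.

\bibitem[Z2]{Z2} Y. Zhao, \emph{Moduli space of sheaves and categorified commutator of functors}, arXiv:2112.12434.

\end{thebibliography}

\end{document}
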